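\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem*{claim}{Claim}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\M}{\mathcal M}
\newcommand{\Mdot}{\dot{\mathcal M}}
\newcommand{\Zh}{\widehat{\mathbb Z}}
\newcommand{\ph}{\widehat\pi}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Out}{Out}

\begin{document}

\title{Unitary TQFTs and the universal pairing in $3$ dimensions}
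\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Calegari, Freedman and Walker proved that the universal pairing of $3$-manifolds is positive. We determine exactly how much of this positivity is seen by unitary TQFTs. Two compact oriented $3$-manifolds with the same marked boundary give the same vector in every unitary TQFT if and only if they differ by exchanging Anosov torus bundle summands whose monodromies are conjugate modulo every integer. Modulo these exchanges, a single real-valued invariant makes the pairing positive definite. With no exceptions at all, there is a real-valued complexity $\bar c$ satisfying $\bar c(AB)^2\le\bar c(AA)\bar c(BB)$, with equality only when $A=B$.

The proof uses Xu's recent profinite rigidity theorem for hyperbolic $3$-manifolds. Along the way we show that unitary TQFTs distinguish all oriented lens spaces, Seifert fibered spaces and non-geometric graph manifolds, and that every unitary TQFT, whether or not it comes from a modular category, represents $\SL(2,\Z)$ through a congruence quotient.
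\end{abstract}

\maketitle

\section{Introduction}

Each generation of $3$-manifold invariants has had its own list of manifolds that it confuses. Homology overlooked the Poincar\'e sphere. The fundamental group overlooked the differences between lens spaces, which had to wait for Reidemeister torsion. The quantum invariants of the late 1980s are organized by gluing rather than by geometry, and for them the list has never been completed.

The universal pairing was introduced in \cite{FKNSWW} to approach this problem for all unitary topological quantum field theories (TQFTs) at once. In dimension four it has null vectors, and these record information that no unitary theory can see. Calegari, Freedman and Walker \cite{CFW} proved that in dimension three it has none. Their theorem leaves two questions. Is this positivity accounted for by actual unitary theories, and if not, by how much does it fail to be? And can the complexity function behind it, which takes values in a large lexicographically ordered set, be replaced by a real-valued one obeying the ordinary Cauchy--Schwarz inequality? We answer both.

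\medskip

We use the notation of \cite{CFW}. For a closed oriented surface $S$, possibly empty or disconnected, $\Mdot(S)$ is the set of compact oriented $3$-manifolds with boundary $S$, up to diffeomorphism rel $S$, and $\M(S)$ is the complex vector space with this basis. We drop $S$ from the notation when it is empty. The closed manifold $A\cup_S\overline B$ is written $AB$, and $(A,B)\mapsto AB$ extends to the sesquilinear \emph{universal pairing} $\langle\cdot,\cdot\rangle:\M(S)\times\M(S)\to\M$. The main theorem of \cite{CFW} is that $\langle v,v\rangle\neq0$ whenever $v\neq0$. A unitary TQFT $Z$ sends $v$ to a vector in a Hilbert space, with $Z(\langle v,v\rangle)=\|Z(v)\|^2$. So the strongest conceivable form of positivity is that every $v\ne0$ has $Z(v)\neq0$ for some $Z$. This turns out to have exactly one family of exceptions.

For $g\in\SL(2,\Z)$ let $T_g$ be the oriented torus bundle with monodromy $g$. It is \emph{Anosov} if $|\tr g|>2$. Two Anosov bundles are \emph{locally conjugate} if they can be written as $T_g$ and $T_{g'}$ with $g$ and $g'$ conjugate in $\SL(2,\Z/N)$ for every $N$. They need not be homeomorphic; an example from \cite{Funar} is
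\[
g=\begin{pmatrix}1&25\\4&101\end{pmatrix},\qquad g'=\begin{pmatrix}1&1\\100&101\end{pmatrix}.
\]
For $A,B\in\Mdot(S)$ write $A\approx B$ if $B$ is obtained from $A$ by replacing some Anosov connected summands by locally conjugate ones. Let $\mathcal N(S)\subset\M(S)$ be the span of the differences $A-B$ with $A\approx B$.

\begin{thmA}
Let $A,B\in\Mdot(S)$. Then $Z(A)=Z(B)$ for every unitary TQFT $Z$ if and only if $A\approx B$.

Moreover, there is a function $L:\Mdot\to\R$ whose linear extension satisfies $L(\langle v,v\rangle)\ge0$ for all $S$ and all $v\in\M(S)$, and such that the following are equivalent:
\begin{enumerate}
\item $L(\langle v,v\rangle)=0$;
\item $Z(v)=0$ for every unitary TQFT $Z$;
\item $v\in\mathcal N(S)$.
\end{enumerate}
\end{thmA}

In particular, if $A_1,\dots,A_k\in\Mdot(S)$ are distinct and have no Anosov summands, then the real matrix $L(A_iA_j)$ is positive definite. For $2\times2$ matrices the exceptions can be removed altogether.

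\begin{thmB}[Real topological Cauchy--Schwarz inequality]
There is a function $\bar c:\Mdot\to[1,\infty)$ such that for all $S$ and all $A,B\in\Mdot(S)$,
\[
\bar c(AB)^2\le\bar c(AA)\,\bar c(BB),
\]
with equality if and only if $A=B$.
\end{thmB}

This sharpens the inequality $c(AB)\le\max(c(AA),c(BB))$ of \cite{CFW}, from which positivity follows at once. It is the inequality asked for in \cite[Question 1.3]{CFW}. That question proposes to obtain $\bar c$ by reparametrizing $c$, and we show in \S\ref{limits} that this is impossible, so a new ordering is needed.

The exceptions in Theorem A come from the following theorem.

\begin{thmC}
In every unitary TQFT, the representation of $\SL(2,\Z)$ on the state space of the torus factors through $\SL(2,\Z/N)$ for some $N$.
\end{thmC}

The closest earlier work is by Funar \cite{Funar}. He used the congruence theorem of Ng and Schauenburg \cite{NS} to show that Turaev--Viro invariants do not separate locally conjugate bundles, and he found pairs which no Reshetikhin--Turaev invariant separates. Those results concern theories built from fusion categories, whereas Theorem C assumes only Atiyah's axioms and unitarity. In the other direction, finite gauge theories determine the profinite completion of the fundamental group \cite{Funar}. This determines the prime and JSJ decompositions \cite{WZ19}, and by a theorem of Xu \cite{Xu26} it determines a hyperbolic manifold. It does not determine orientations, lens spaces, certain Seifert fibered spaces \cite{Hempel}, or certain graph manifolds \cite{Wilkes18}. Nor do the $\SU(2)$ invariants fill the gap: they confuse $L(65,8)$ with $L(65,18)$ \cite{Jeffrey}, and Liu \cite{Liu} showed that their Turaev--Viro versions separate some of Hempel's pairs but not others.

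The main new steps in the proof are therefore these:
\begin{itemize}
\item a way to read off, from unitary TQFTs of a connected sum, the quantum invariants of the finite covers of each summand;
\item the recovery of the Reidemeister torsion of a lens space of order $p$ from the $\SU(p)$ theories;
\item an inequality for $\SU(2)$ invariants of covers of a graph manifold, which removes its profinite ambiguity;
\item a proof of the congruence property which uses only the different ways in which one product manifold fibers over the circle.
\end{itemize}
We use the theorem of \cite{CFW} to pass from closed manifolds to manifolds with boundary, so we do not obtain a new proof of it. Theorems A and B also rely on \cite{Xu26}, which is at present a preprint (see also \cite{Hou}). It enters only through Theorem \ref{xu}, and Theorem C does not depend on it.

\section{Universal pairings}

\subsection{Definitions}

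Manifolds are oriented, and equality means orientation-preserving diffeomorphism rel boundary. A \emph{unitary TQFT} is a symmetric monoidal functor from oriented $3$-dimensional bordisms to finite dimensional Hilbert spaces which takes the reflection of a bordism to the adjoint operator. There is no framing anomaly, and no extension to circles is assumed. These theories are closed under tensor product, complex conjugation and direct sum. Direct sum adds the invariants of connected closed manifolds. The trivial theory is denoted $\mathbf 1$.

Write $A\sim B$ if $Z(A)=Z(B)$ for all unitary $Z$. Write $\ph(X)$ for the profinite completion of $\pi_1(X)$, and $\Gamma(N)$ for the kernel of $\SL(2,\Z)\to\SL(2,\Z/N)$. For complex numbers, $x\doteq y$ means that $x$ is $y$ times a root of unity. We need the following immediate consequence of the inequality of \cite{CFW}.

\begin{theorem}[Calegari--Freedman--Walker]\label{cfw}
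If $A,B\in\Mdot(S)$ and $AA=AB=BB$, then $A=B$.
\end{theorem}

\subsection{Separation and linear independence}

\begin{lemma}\label{dedekind}
Let $\mathcal F$ be a family of complex functions on a set, containing $1$ and closed under products. Suppose $\sum_{i=1}^k a_if(x_i)=0$ for all $f\in\mathcal F$. Then the $a_i$ sum to zero over each class of points that $\mathcal F$ does not separate.
\end{lemma}

\begin{proof}
The restrictions of $\mathcal F$ to $\{x_1,\dots,x_k\}$ span a unital algebra. By interpolation it contains the indicator function of each class.
\end{proof}

For a function $F$ on $\Mdot$ and a positive integer $t$, put $F_t(M)=\prod_i(t+F(M_i))$, where the $M_i$ are the components of $M$.

\begin{lemma}\label{components}
Let $\mathcal F$ be a family of functions on $\Mdot$ which contains $1$ and is closed under products and under $F\mapsto F_t$. If $\mathcal F$ does not separate $M$ from $M'$, then their components can be paired off so that $\mathcal F$ separates no pair. In particular this applies to unitary TQFTs.
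\end{lemma}

\begin{proof}
The polynomials $F_t(M)$ and $F_t(M')$ in $t$ agree, so $\sum F(M_i)=\sum F(M'_j)$ for all $F$. Now apply Lemma \ref{dedekind}. For a TQFT, $Z_t$ is the partition function of $Z\oplus\mathbf 1^{\oplus t}$.
\end{proof}

\begin{lemma}\label{doubles}
The Anosov summands of $AB$ include those of $A$ and of $\overline B$. If $A=B$ there are no others.
\end{lemma}

\begin{proof}
The first statement is clear. Cut $A$ along essential spheres and disks. This shows that the prime summands of $AA$ are the closed summands of $A$ and $\overline A$, copies of $S^1\times S^2$, and doubles of irreducible manifolds $X$ with nonempty incompressible boundary. If such a double has infinite solvable fundamental group, then $X$ is an $I$-bundle over the torus or Klein bottle, and the double is flat.
\end{proof}

\subsection{Overview}

In \S\ref{prime} we show that if $M\sim M'$, then their prime summands are paired by profinite isomorphisms with two extra properties. We call these isomorphisms \emph{matchings}. We then deduce Theorems A and B from Theorem C and from a rigidity theorem for matchings, whose proof fills \S\S\ref{seifert}--\ref{assembly}. The table shows what has to be done in each case.

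\begin{center}
\small
\begin{tabular}{lll}
prime factor & what $\ph$ leaves open & what settles it\\ \hline
lens space $L(p,q)$ & $q$ & $\SU(p)$ theories\\
$\HH^2\times\R$ manifold & Seifert invariants & $\SU(2)$ theories on covers\\
other Seifert, or hyperbolic & orientation & Dijkgraaf--Witten theories\\
non-geometric & scaling of fibers & $\SU(2)$ theories on covers\\
Anosov bundle & monodromy & only its local conjugacy class\\
\end{tabular}
\end{center}

Theorem C is proved in \S\ref{congruence}, independently of \S\S\ref{prime}--\ref{assembly}. Appendix \ref{app} collects what we use about gauging and about the $\SU(n)$ theories. In particular it defines, for $r>n\ge2$, the invariant $\tau(M,\xi)=\tau_{n,r}(M,\xi)$ of a closed manifold with an \emph{admissible} character $\xi$ of its fundamental group. For trivial $\xi$ this is the Reshetikhin--Turaev invariant $\tau(M)$.

\section{Prime decomposition}\label{prime}

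\subsection{Matchings}

Let $P,P'$ be closed and connected. An isomorphism $\Phi:\ph(P)\to\ph(P')$ sets up a correspondence between their finite covers, and between the finite order characters of these covers. We mark corresponding objects with a prime.

\begin{definition}
The isomorphism $\Phi$ is a \emph{matching} if the following hold.
\begin{itemize}
\item[(M1)] For every homomorphism $\psi$ from $\ph(P')$ to a finite group $G$, we have $(\psi\Phi)_*[P]=\psi_*[P']$ in $H_3(G;\Z)$.
\item[(M2)] For each $n,r$ there is a constant $C\neq0$ such that
\[
\tau(Q',\xi')\doteq C^d\,\tau(Q,\xi)
\]
for every connected cover $Q\to P$ of finite degree $d$ and every admissible character $\xi$ of $\pi_1(Q)$.
\end{itemize}
\end{definition}

A matching restricts to a matching of corresponding finite covers; for (M1) this follows from the transfer. By (M1) a matching preserves linking forms, since these are computed from cup products and Bocksteins of classes pulled back from finite quotients.

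\begin{lemma}\label{nonzero}
For each $n,r$, every closed irreducible $P$ has a connected finite cover $Q$ with $\tau(Q)\neq0$.
\end{lemma}

\begin{proof}
If $\pi_1(P)$ is finite take $S^3$. Any other Seifert fibered space is covered by a circle bundle whose Euler number is divisible by any prescribed integer, and \eqref{bundle} applies. Non-geometric graph manifolds are covered by Lemma \ref{aligned} below. All remaining manifolds virtually fiber over the circle \cite{Agol,PW}. The cyclic covers of a fibered manifold have $|\tau|=|\tr U^k|$, where $U$ is a unitary operator on a nonzero space, and $U^k$ comes arbitrarily close to the identity.
\end{proof}

\begin{proposition}\label{matching}
Let $M\sim M'$ be closed and connected. Then they have the same number of $S^1\times S^2$ summands, and their irreducible summands can be paired off by matchings.
\end{proposition}

\begin{proof}
We begin with a version of Lov\'asz's counting argument \cite{Lovasz}. Fix a finite group $G$. By \S\ref{gauging}, every unitary $G$-theory $W$ satisfies
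\[
\sum_{\psi:\pi_1(M)\to G}W(M,\psi)=\sum_{\psi':\pi_1(M')\to G}W(M',\psi').
\]
These theories are closed under tensor product. So by Lemma \ref{dedekind}, for each $\psi'$ there is a $\psi$ with $W(M,\psi)=W(M',\psi')$ for all $W$. One such $W$ evaluates $\mathbf1\oplus\mathbf1$ on the total space of the $G$-bundle, and it shows that $\psi$ is onto when $\psi'$ is.

Let $\psi'$ run through the finite quotients of $\ph(M')$. The sets of such $\psi$ are finite and nonempty. They form an inverse system, because $G$-theories pull back along homomorphisms. A point of the inverse limit is a surjection $\Phi:\ph(M)\to\ph(M')$. There is likewise a surjection in the other direction, and finitely generated profinite groups are Hopfian. So $\Phi$ is an isomorphism, and
\begin{equation}\label{allW}
W(M,\psi'\Phi)=W(M',\psi')\qquad\text{for all $G$, $W$ and $\psi'$.}
\end{equation}

By \cite[Theorem A]{WZ19}, the numbers of $S^1\times S^2$ summands agree, and the irreducible summands can be indexed so that $\Phi$ takes $\ph(P_i)$ to a conjugate of $\ph(P_i')$. This defines isomorphisms $\Phi_i:\ph(P_i)\to\ph(P'_i)$.

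Given a homomorphism from $\ph(P'_i)$ to a finite group, extend it trivially over the other free factors and apply \eqref{allW} to the twisted Dijkgraaf--Witten theories. The fundamental class of a connected sum maps to the sum of the classes of its irreducible summands, so this gives (M1) for $\Phi_i$.

For (M2), choose for each $i$ a connected cover $Q_i\to P_i$ of degree $d_i$ and an admissible character $\xi_i$. Let $d$ be a common multiple of the $d_i$. Since $\pi_1(M)$ is a free product, it has a monomial representation of degree $d$ with finite image whose restriction to $\pi_1(P_i)$ is $d/d_i$ copies of the representation induced from $\xi_i$. This defines a cover of $M$ with a character. Its components are connected sums, built in total from $d/d_i$ copies of each $(Q_i,\xi_i)$ and some copies of $S^1\times S^2$. The corresponding cover of $M'$ is built in the same way from the $(Q'_i,\xi'_i)$. It has the same number of components and, by \cite{WZ19} again, the same number of $S^1\times S^2$ summands. So \eqref{allW} and \eqref{sum} give
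\[
\prod_i\tau(Q_i,\xi_i)^{d/d_i}\doteq\prod_i\tau(Q'_i,\xi'_i)^{d/d_i}.
\]
By Lemma \ref{nonzero} we may first choose the $Q_j$, with trivial characters, so that the left side is nonzero. Then every $\tau(Q'_j)$ is nonzero too. Now keep $Q_j$ fixed for $j\ne i$ and vary $(Q_i,\xi_i)$. This gives (M2) for $\Phi_i$, with $C=\prod_{j\neq i}(\tau(Q_j)/\tau(Q'_j))^{1/d_j}$.
\end{proof}

The proof of the next theorem is deferred to \S\S\ref{seifert}--\ref{assembly}.

\begin{theorem}[Prime rigidity]\label{rigidity}
Suppose there is a matching between closed irreducible manifolds $P$ and $P'$. Then either $P=P'$, or $P$ and $P'$ are locally conjugate Anosov bundles.
\end{theorem}

Together with Lemma \ref{components} and Proposition \ref{matching}, it shows that
\begin{equation}\label{closed}
M\sim M'\ \Longrightarrow\ M\approx M'\qquad\text{for closed $M$ and $M'$.}
\end{equation}

\subsection{Proof of Theorem A}

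Let $T_g$ and $T_{g'}$ be locally conjugate. The number $Z(T_g)$ is the trace of $g$ on the state space of the torus, so $Z(T_g)=Z(T_{g'})$ by Theorem C. A unitary TQFT is a direct sum of unitary TQFTs with $\dim Z(S^2)=1$ \cite{DJ,Sawin}, and in each of these the vector of a punctured manifold is determined by the invariant of the closed one. Hence $A\approx B$ implies $A\sim B$.

Conversely, let $A\sim B$. Then $AA\sim AB\sim BB$, so $AA\approx AB\approx BB$ by \eqref{closed}. In particular these three manifolds have the same number of Anosov summands. By Lemma \ref{doubles}, every Anosov summand of $AB$ therefore comes from $A$ or $\overline B$.

Choose an injection from the set of local conjugacy classes to the set of Anosov bundles which commutes with reversal of orientation. This is possible because there are infinitely many chiral and infinitely many amphichiral Anosov bundles. Let $X^\flat$ be the result of replacing each Anosov summand of $X$ by the image of its class. Then
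\[
A^\flat B^\flat=(AB)^\flat=(AA)^\flat=A^\flat A^\flat,
\]
and likewise $A^\flat B^\flat=B^\flat B^\flat$. Theorem \ref{cfw} gives $A^\flat=B^\flat$. By uniqueness of the prime decomposition rel boundary, $A\approx B$.

There are only countably many marked manifolds. So there is a sequence $Z_1,Z_2,\dots$ of unitary TQFTs, containing $\mathbf1$ and closed under tensor product, which separates all pairs $A\not\approx B$ for all $S$. Choose $\epsilon_i>0$ so small that $L=\sum\epsilon_i(Z_i+\overline{Z}_i)$ converges on each closed manifold. Then
\[
L(\langle v,v\rangle)=\sum_i\epsilon_i\big(\|Z_i(v)\|^2+\|\overline{Z}_i(v)\|^2\big)\ge0 .
\]
Thus (3) implies (2), and (2) implies (1). If (1) holds, then $Z_i(v)=0$ for all $i$. Apply Lemma \ref{dedekind} to the functions $A\mapsto\ell(Z_i(A))$, where $\ell$ is a linear functional on $Z_i(S)$. The coefficients of $v$ sum to zero on each $\approx$-class, which is (3).\qed

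\subsection{Proof of Theorem B}

Let $\mathcal F$ be the set of functions $F:\Mdot\to\C$ which are multiplicative under disjoint union, satisfy $F(\overline M)=\overline{F(M)}$, and have the property that the $2\times2$ matrix $F(A_iA_j)$ is positive semidefinite for all $S$ and all $A_1,A_2\in\Mdot(S)$. It contains the unitary TQFTs, and it is closed under products by Schur's theorem.

It is also closed under $F\mapsto F_t$. Closed components of the $A_i$ change the matrix $F_t(A_iA_j)$ only by a diagonal congruence, so suppose there are none. Then this matrix is a sum of matrices indexed by the unions $S'$ of components of $S$. If $A_i=A_i'\sqcup A_i''$ and $A_j=A'_j\sqcup A_j''$ with $\partial A_i'=\partial A_j'=S'$, the $(i,j)$ entry is $F(A_i'A_j')\,t^{b_0(A_i''A_j'')}$, and otherwise it is zero. Each of these matrices is positive semidefinite.

Now let $z$ be any function from Anosov bundles to the closed unit disk with $z(\overline P)=\overline{z(P)}$. Let $z(X)$ be the product of its values on the Anosov summands of $X$. By Lemma \ref{doubles},
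\[
z(AA)=|z(A)|^2\qquad\text{and}\qquad|z(AB)|\le|z(A)|\,|z(B)|,
\]
so $z\in\mathcal F$. These functions determine the multiplicity of each oriented Anosov summand. By Lemma \ref{components} and \eqref{closed}, it follows that $\mathcal F$ separates the points of $\Mdot$.

Choose a separating sequence $F_1,F_2,\dots$ in $\mathcal F$, and put
\[
\bar c=1+\sum_k\epsilon_k\big(|F_k|+\operatorname{Re}F_k\big),
\]
with $\epsilon_k>0$ small enough for pointwise convergence. Both $|F_k|$ and $\operatorname{Re}F_k$ give positive semidefinite $2\times2$ matrices. So the matrix of $\bar c$ for a pair $A,B$ is the all-ones matrix plus a real positive semidefinite matrix $H$, and
\[
\bar c(AA)\bar c(BB)-\bar c(AB)^2=\det H+(H_{11}+H_{22}-2H_{12})\ge0 .
\]
If equality holds, then $(1,-1)$ is a null vector of the matrix of every $F_k$, which means that $F_k(AA)=F_k(AB)=F_k(BB)$. Hence $AA=AB=BB$, and $A=B$ by Theorem \ref{cfw}.\qed

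\section{Seifert fibered factors}\label{seifert}

From here to the end of \S\ref{assembly}, $\Phi:\ph(P)\to\ph(P')$ is a matching of closed irreducible manifolds. We use the following results.

\begin{theorem}[Wilton--Zalesskii \cite{WZ17}; Wilkes \cite{Wilkes17}]\label{wilkes}
Let $Y,Y'$ be closed irreducible $3$-manifolds with $\ph(Y)\cong\ph(Y')$. If $Y$ is geometric then $Y'$ has the same geometry. If $Y$ is Seifert fibered, then $Y$ and $Y'$ are homeomorphic, possibly reversing orientation, unless they are lens spaces or have geometry $\HH^2\times\R$.

If $X$ is Seifert fibered over a hyperbolic orbifold, with or without boundary, then the closure of the fiber subgroup is the unique maximal virtually central normal procyclic subgroup of $\ph(X)$.
\end{theorem}

\subsection{Lens spaces}

Let $P=L(p,q)$, $p\ge2$, be obtained from a solid torus with meridian $m$ and core $\ell$ by filling the slope $qm+p\ell$. Then $P'=L(p,q')$, and $\Phi(\ell)=u\ell'$ for some unit $u$ modulo $p$. The self-linking of $\ell$ is $q/p$ up to a universal sign, so (M1) gives
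\begin{equation}\label{linking}
q\equiv u^2q'\pmod p.
\end{equation}
Take $n=p$ and $r\equiv p\pmod{2p}$, so that all characters are admissible. For $0\le a<p$, let $\xi_a$ be the character whose line bundle is Poincar\'e dual to $a\ell$. Since $\Phi$ preserves linking forms, $\xi_a$ corresponds to $\xi'_{ua}$. Applying (M2) to the universal cover shows that $|C|=1$, so
\begin{equation}\label{lenseq}
|\tau(P,\xi_a)|=|\tau(P',\xi'_{ua})|.
\end{equation}
That torsion should govern such invariants at large level is a prediction of Witten; compare \cite{Jeffrey,HT}. Here it can be computed directly.

\begin{lemma}\label{torsion}
Suppose $\zeta=(-1)^{p-1}e^{2\pi ia/p}$ is not $1$. There are numbers $K_r>0$, depending only on $p$ and $r$, such that
\[
\lim_{r\to\infty}K_r\,|\tau(L(p,q),\xi_a)|=\frac1{|1-\zeta|\,|1-\zeta^q|}.
\]
\end{lemma}

\begin{proof}
Index the coordinates of weights by $j\in\Z/p$, so that $\rho_j=\frac{p-1}2-j$ for $0\le j<p$. The $a$-th fundamental weight $\omega_a$ pairs with a weight to give the sum of its first $a$ coordinates. By \S\ref{lines}, $|\tau(P,\xi_a)|=|R(U)_{\mu\rho}|$, where $U$ has first column $(q,p)$ and
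\[
\mu=\rho+(r-p)\omega_a=\rho^{(a)}+r\omega_a,\qquad\rho^{(a)}_j=\rho_{j-a}.
\]
We apply \eqref{divides}. The condition $w\rho\equiv q\mu$ has exactly $p$ solutions $w_t$, indexed by $t\in\Z/p$ and given by $(w_t\rho)_j=\rho_{q(j-a)+t}$. They satisfy
\[
\det w_t=(-1)^{(p-1)t}\det w_0,\qquad\langle\omega_a,w_t\rho\rangle\equiv\langle\omega_a,w_0\rho\rangle-at\pmod p,
\]
and $\langle\rho^{(a)},w_t\rho\rangle=E(t)$, where $E(t)=\sum_j\rho_j\rho_{qj+t}$. Hence, up to a positive factor depending only on $p$ and $r$,
\[
|\tau(P,\xi_a)|=\Big|\sum_{t\in\Z/p}\zeta^te^{-2\pi iE(t)/rp}\Big|=\frac{2\pi}{rp}\Big|\sum_t\zeta^tE(t)\Big|+O(r^{-2}).
\]
Here we used that $\zeta$ is a nontrivial $p$-th root of unity. Finally, we have $\sum_t\zeta^tE(t)=\big(\sum_j\rho_j\zeta^{-qj}\big)\big(\sum_j\rho_j\zeta^j\big)$ and $\big|\sum_j\rho_j\zeta^j\big|=p/|1-\zeta|$.
\end{proof}

As $a$ varies, $\zeta$ runs through all $p$-th roots of unity, and replacing $a$ by $ua$ replaces $\zeta$ by $\zeta^u$. So \eqref{lenseq} gives
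\[
|1-\zeta|\,|1-\zeta^q|=|1-\zeta^u|\,|1-\zeta^{uq'}|\qquad\text{whenever }\zeta^p=1\neq\zeta.
\]
By Franz's independence lemma, exactly as in the classification of lens spaces \cite{Cohen}, this forces $u\equiv\pm1$ or $u\equiv\pm q$. By \eqref{linking}, either $q'\equiv q$ or $qq'\equiv1$. In both cases $P=P'$.

\subsection{The geometry $\HH^2\times\R$}

By Theorem \ref{wilkes}, $\Phi$ induces an isomorphism between the completed fundamental groups of the base orbifolds $O$ and $O'$. The base is orientable exactly when the fiber is central. In the orientation double cover each singular fiber appears twice, with unchanged invariant. So we may assume that both bases are orientable.

The conjugacy classes of maximal finite subgroups in the completion of a Fuchsian group are those of its cone points \cite[Theorem 5.1]{BCR}. So $\Phi$ pairs the cone points of $O$ and $O'$, preserving their orders. Corresponding covers have the same genus and are branched in the same way over paired points. Both Euler numbers vanish, so it suffices to show that paired singular fibers have the same invariant in $\Q/\Z$. Fix a cone point $x$ of order $\alpha\ge3$, with invariant $a/\alpha$ in $P$ and $a'/\alpha$ in $P'$.

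\begin{claim}
The orbifold $O$ has connected covers of arbitrarily large genus with exactly $2\alpha$ cone points, all of order $\alpha$ and lying over $x$.
\end{claim}

\begin{proof}
Take a regular surface cover of $O$, of genus $g$, and then its mod $l$ homology cover for a large prime $l$. Divide by the stabilizer of a point over $x$, which is cyclic of order $\alpha$. Each nontrivial element of the stabilizer acts nontrivially on the mod $l$ homology of the first surface, so it has $O(l^{2g-1})$ fixed points on the second. By Riemann--Hurwitz the quotient $O_1$ has genus at least $2$. It has a cone point $x_1$ of order $\alpha$ over $x$.

Let $d$ be a large multiple of twice the product of the cone orders of $O_1$. Send the generator at $x_1$ to a permutation of $d$ letters with $2\alpha$ fixed points and all other cycles of length $\alpha$. Send every other cone generator to a permutation whose cycles all have the full order. These permutations are even, so their product is a commutator, and one handle of $O_1$ can be used to satisfy the defining relation. A second handle can be used to make the action transitive.
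\end{proof}

Pull $P$ and $P'$ back to such a cover, of genus $g$, obtaining $Q$ and $Q'$. As in \cite{Liu} we use the $\SU(2)$ theory with $r$ divisible by $\alpha$; we take $r=3\alpha$. The constant $C$ in (M2) is a root of unity, because a cover of $P$ of the form $\Sigma\times S^1$ corresponds to the same manifold. So $\tau(Q')\doteq\tau(Q)$.

Since $Q$ has Euler number zero, it is obtained from a product by $2\alpha$ fillings whose matrices $U_i$ have first columns $(a_i,\alpha)$, with $a_i\equiv a\pmod\alpha$ and $\sum a_i=0$. Put $k=2g-2+2\alpha$. By \eqref{product},
\[
\tau(Q)\doteq\sum_{j=1}^{r-1}\delta_j^{-k}\prod_iR(U_i)_{j1}.
\]
By \eqref{divides}, $R(U_i)_{j1}$ vanishes unless $aj\equiv\epsilon\pmod\alpha$ with $\epsilon=\pm1$. In that case it is a constant times $\epsilon\exp(\pi ia_ij^2/2r\alpha)\exp(-\pi i\epsilon j/r\alpha)$. The quadratic phases cancel in the product. Define $b$ by $ab\equiv1\pmod\alpha$ and $|b|<\alpha/2$, and substitute $y=\epsilon j$. Up to a root of unity and a positive factor depending only on $\alpha$ and $k$, we find that $\tau(Q)$ equals
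\[
f_k(b)=\sum_{y\in\{b-\alpha,\,b,\,b+\alpha\}}\sin(\pi y/r)^{-k}\,e^{-2\pi iy/r}.
\]

Thus $f_k(b')\doteq f_k(b)$ for infinitely many even $k$. The three values of $|\sin(\pi y/r)|$ are distinct, so $f_k(b)\neq0$ for large $k$. The ratios $f_k(b')/f_k(b)$ are roots of unity in a fixed number field, so one value $\omega$ occurs infinitely often. Comparing growth rates gives $b'=\pm b$. If $b'=-b$, comparing the three terms in turn gives $e^{4\pi iy/r}=\omega$ for all three $y$. This is impossible, since $e^{4\pi i\alpha/r}\neq1$. Hence $a'\equiv a\pmod\alpha$, and $P=P'$.

\subsection{The other Seifert geometries}

Here Theorem \ref{wilkes} gives $P'=P$ or $P'=\overline P$. Suppose $P'=\overline P\ne P$. Then $\Phi$ is an automorphism of $\ph(P)$ which negates the fundamental class, and we derive a contradiction.

Suppose $\pi_1(P)$ is finite and not cyclic, so that its order is divisible by $4$. An odd power of $\Phi$ has order a power of $2$. It preserves a Sylow $2$-subgroup, and a subgroup of order $4$ inside that. This subgroup acts freely on $S^3$, so it is cyclic. By the transfer, the power of $\Phi$ acts as $-1$ on $H_3(\Z/4)=\Z/4$. But every automorphism of $\Z/4$ acts trivially there.

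Suppose $P$ has geometry Nil or $\widetilde{\SL}_2$. Choose a cover $Q$ which is a circle bundle with Euler number $e$ divisible by $4$. By Theorem \ref{wilkes}, $Q'$ is a circle bundle with Euler number $\pm e$. Covers preserve the sign of the Euler number, so it is $-e$. The linking forms of $Q$ and $Q'$ are then $\langle1/e\rangle$ and $\langle-1/e\rangle$, in some order. These are not isomorphic, since $-1$ is not a square modulo $4$.

The chiral flat manifolds are the bundles $T_g$ with $g$ of order $3$, $4$ or $6$. Put $m=3$, $4$ or $3$ respectively. An automorphism of $\Zh^2\rtimes_g\Zh$ acts by some $u\in\GL(2,\Zh)$ on the fiber and by some $\lambda\in\Zh^\times$ on the base. We have $ugu^{-1}=g^\lambda$, and the fundamental class is multiplied by $\lambda\det u$. If $\lambda\equiv1\pmod m$, then $u$ is multiplication by a unit of $\Zh[g]$, whose norm is $1$ modulo $m$. If $\lambda\equiv-1$, then $u$ is such a map composed with complex conjugation. In both cases $\lambda\det u\equiv1\not\equiv-1\pmod m$.

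\section{Hyperbolic and Sol factors}

\subsection{Hyperbolic case}

Xu proves that lattices in $\mathrm{PSL}(2,\C)$ with isomorphic profinite completions are isomorphic, and that $\Out(\Gamma)\cong\Out(\widehat\Gamma)$ for every such lattice $\Gamma$. The finite group $\Out(\Gamma)$ injects into $\Out(\widehat\Gamma)$, so with Mostow rigidity his result takes the following form.

\begin{theorem}[Xu \cite{Xu26}]\label{xu}
Let $X,X'$ be orientable hyperbolic $3$-manifolds of finite volume. Every isomorphism $\ph(X)\to\ph(X')$ is induced, up to conjugation, by an isometry.
\end{theorem}

If $P$ is hyperbolic, $\Phi$ is therefore induced by an isometry $P\to P'$. Fundamental groups of closed $3$-manifolds are good in the sense of Serre (see \cite{WZ19}), so $[P']$ has nonzero image in $H_3(G;\Z/3)$ for some finite quotient $G$. By (M1) the isometry preserves orientation.

\subsection{Anosov bundles}\label{anosov}

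Let $P=T_g$ be Anosov. Then $P'$ is a Sol manifold with $b_1=1$, so $P'=T_{g'}$. The isomorphism $\Phi$ acts by some $u\in\GL(2,\Zh)$ on the fibers and by some $\lambda\in\Zh^\times$ on the bases. We have $ugu^{-1}=g'^{\lambda}$, and $\lambda\det u=1$ by (M1).

The $k$-fold cyclic covers have torsion of order $|2-\tr g^k|=|2-\tr g'^k|$. Taking $k=1,2$ gives $\tr g=\tr g'$. Let $\varepsilon$ be an eigenvalue of $g'$. Since $\tr g'^\lambda=\tr g'$, we have $\varepsilon^\lambda\equiv\varepsilon^{\pm1}$ modulo each prime $\mathfrak p$ of $\Q(\varepsilon)$. So $\lambda\equiv\pm1$ modulo the multiplicative order of $\varepsilon$ mod $\mathfrak p$. By the primitive divisor theorem \cite{Schinzel}, every sufficiently large integer is such an order. Hence $\lambda=\pm1$.

Reversing the orientations of both the base and the fiber of $P'$ if necessary, we get $\lambda=\det u=1$. So $P$ and $P'$ are locally conjugate.

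\subsection{Semi-bundles}\label{semi}

Any other Sol manifold is a \emph{semi-bundle}: the union of two twisted $I$-bundles over the Klein bottle along a torus $T$. Then $\pi_1(P)/\pi_1(T)$ is infinite dihedral, and its standard generators $x,y$ correspond to the two pieces. There is a unique double cover with $b_1=1$, and it is an Anosov bundle with fiber $T$. The same holds for $P'$.

By \S\ref{anosov} applied to these double covers, $\Phi$ takes $\ph(T)$ to $\ph(T')$ and $xy$ to $(x'y')^{\pm1}$. After a conjugation, $\Phi$ takes $x$ to $x'$ or $y'$. The images of $x$ and $y$ are then adjacent reflections in the discrete dihedral group, and after a further conjugation they are $x'$ and $y'$ in some order. So $\Phi$ preserves the splitting along $T$. We finish this case in the next section.

\section{Assembly}\label{assembly}

Now $P$ is non-geometric, and cut along its JSJ tori, or it is a semi-bundle, and cut along $T$. Each piece $X_v$ is hyperbolic, \emph{major} (Seifert fibered over a hyperbolic orbifold), or \emph{minor} (the twisted $I$-bundle over the Klein bottle). Minor pieces are leaves of the dual graph.

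By the main theorem of \cite{WZ19}, or by \S\ref{semi}, there is a $\Phi$-equivariant isomorphism of profinite Bass--Serre trees. It pairs the pieces and tori of $P$ and $P'$, preserving types. It also gives isomorphisms
\[
\Phi_v:\ph(X_v)\to\ph(X'_v),\qquad\Phi_e:H_1(T_e;\Zh)\to H_1(T'_e;\Zh),
\]
which are restrictions of $\Phi$, and are compatible with the inclusions, up to conjugation. These data restrict to corresponding finite covers. By Theorem \ref{wilkes}, $\Phi_v$ takes the fiber $h_v$ of a major piece to $\lambda_vh'_v$, where $\lambda_v\in\Zh^\times$ is well defined up to sign.

The role of these scale factors was discovered by Wilkes \cite{Wilkes18}, and the gluing argument in \S\ref{gluing} follows the pattern of \cite{Wilkes18,Xu25}. The new point is Lemma \ref{scale}.

\subsection{Aligned covers}

Fix $n,r$, and let $N$ be as in \S\ref{sun}. The following lemma does not involve $\Phi$.

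\begin{lemma}\label{aligned}
Every non-geometric graph manifold has a connected finite cover $Q$ with the following properties. Its JSJ pieces are products $F_v\times S^1$ with $F_v$ orientable and $\chi(F_v)<0$. The fibers can be oriented so that on each JSJ torus the two fibers are congruent modulo $N$. Finally,
\[
|\tau(Q)|=\sum_\mu\delta_\mu^{\chi}>0,\qquad\text{where }\chi=\sum_v\chi(F_v).
\]
\end{lemma}

\begin{proof}
First pass to a cover whose pieces are products with orientable bases of positive genus \cite{LW}, and orient the fibers. On a torus $T_e$ with fibers $h_v,h_w$, define
\[
\Lambda_e=\{xh_v+yh_w: x+y\equiv0\bmod N\}\subset H_1(T_e).
\]
Both fibers have order $N$ in $H_1(T_e)/\Lambda_e$. For a given piece, take the direct sum of these finite groups over its boundary tori and identify the classes of its fiber. The result is a finite abelian group $G_v$ in which each summand embeds.

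Take a cyclic cover of the piece, of degree $|G_v|$, dual to a nonseparating vertical torus. Each boundary torus has $|G_v|$ lifts, so the boundary curves of the new base sum to zero in $G_v$. Hence the maps from the boundary tori to $G_v$ extend over the piece. The resulting cover restricts over each $T_e$ to copies of the cover defined by $\Lambda_e$. Take enough copies of these covers to equalize their degrees, glue them, and pass to a component. The new fibers $Nh_v$ and $Nh_w$ differ by $N(h_v-h_w)\in N\Lambda_e$, as required.

Altering each gluing map by an element of $\Gamma(N)$ does not change $|\tau|$. In this way we can make the oriented fibers agree exactly, and obtain a circle bundle. A further $N$-fold cyclic cover, dual to a nonseparating vertical torus in one piece, preserves the congruences and makes the Euler number of this bundle divisible by $N$. Now apply \eqref{bundle}.
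\end{proof}

\subsection{Scale factors}

\begin{lemma}\label{scale}
If $P$ is a non-geometric graph manifold, then $\lambda_v=\pm\lambda_w$ for any two adjacent major pieces.
\end{lemma}

\begin{proof}
Take $n=2$ and any $r\ge3$, and let $Q\to P$ be the cover of Lemma \ref{aligned}. Its pieces cover major pieces of $P$ and inherit their scale factors, and every adjacency between major pieces lifts. So we may work with $Q$. The pieces of $Q'$ are products $F'_v\times S^1$ with $\chi(F'_v)=\chi(F_v)$, because their fibers are central and their base groups have free profinite completions.

Applying $\Phi_e$ to the congruence $h_v\equiv h_w$ gives $\lambda_vh'_v\equiv\lambda_wh'_w\pmod N$. So each gluing matrix of $Q'$ is triangular modulo $N$. By \S\ref{sun} it acts as a unitary monomial matrix, which permutes the labels $j$ by multiplication by $(\lambda_v/\lambda_w)^{\pm1}$. Call a labeling $(j_v)$ of the pieces \emph{consistent} if it is compatible with all these permutations. A consistent labeling is determined by its value on any one piece. By \eqref{product} and the weighted inequality of arithmetic and geometric means,
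\[
|\tau(Q')|\le\sum_{(j_v)}\prod_v\delta_{j_v}^{\chi(F_v)}\le\sum_v\frac{\chi(F_v)}{\chi}\sum_{(j_v)}\delta_{j_v}^{\chi}\le\sum_{j=1}^{r-1}\delta_j^\chi=|\tau(Q)|,
\]
where $(j_v)$ runs over consistent labelings. Hence the constant in (M2) has $|C|\le1$. Exchanging the roles of $P$ and $P'$ gives $|C|\geq1$. So equality holds throughout.

It follows that for each $v$ there is a consistent labeling with $j_v=1$, and that it has $\delta_{j_w}=\delta_1$ for all $w$. Since $\delta_j$ is proportional to $\sin(\pi j/r)$, this gives $\lambda_v/\lambda_w\equiv\pm1\pmod r$ for $w$ adjacent to $v$. As $r$ is arbitrary, $\lambda_v/\lambda_w=\pm1$.
\end{proof}

\begin{lemma}\label{integral}
There is $\lambda\in\Zh^\times$ such that $\Phi_e=\lambda\phi_e$ for every $e$, where $\phi_e:H_1(T_e)\to H_1(T'_e)$ is an integral isomorphism preserving boundary orientations. If there is a hyperbolic piece $X_v$, then $\lambda=1$, and the $\phi_e$ on $\partial X_v$ are induced by one homeomorphism $X_v\to X'_v$.
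\end{lemma}

\begin{proof}
The chain complex of the profinite tree gives a Mayer--Vietoris map $H_3(\ph(P);\Z/m)\to\bigoplus_eH_2(\ph(T_e);\Z/m)$, which sends $[P]$ to $\sum_e[T_e]$. It commutes with $\Phi$, so (M1) gives $\det\Phi_e=1$.

Suppose $\Phi_e$ takes independent primitive integral classes $x,y$ to $\kappa x',\nu y'$, where $x',y'$ are primitive integral classes and $\kappa,\nu\in\Zh^\times$. Then $\kappa\nu\,(x'\cdot y')=x\cdot y$. The only rational numbers in $\Zh^\times$ are $\pm1$, so $\kappa\nu=\pm1$. If moreover $\nu=\pm\kappa$, then $\kappa^{-1}\Phi_e$ is rational, hence integral. If three pairwise independent classes are treated in this way, their factors necessarily agree up to sign.

The last remark applies on the boundary of a minor piece, unless its neighbor is hyperbolic. Indeed, a minor piece has two fiber slopes, namely the eigenlines of the involution of its boundary group, and $\Phi_e$ preserves both. They differ from the fiber slopes of the neighbor.

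On a hyperbolic piece, $\Phi_v$ is induced by an isometry, by Theorem \ref{xu}. The closures of the cusp subgroups form a malnormal family \cite[Lemma 4.5]{WZ17}, so this isometry takes $T_e$ to $T'_e$ and induces $\Phi_e$. Thus $\lambda_w=\pm1$ for adjacent major pieces. Since $\lambda_w\lambda_{w'}=\pm1$ for adjacent major pieces $w,w'$, all scale factors are $\pm1$ if there is a hyperbolic piece. If there is none, they all equal $\pm\lambda$ for a single $\lambda$, by Lemma \ref{scale}.

In every case $\phi_e=\lambda^{-1}\Phi_e$ is integral. Finally $\lambda^2\det\phi_e=1$, and $-1$ is not a square in $\Zh$, so $\det\phi_e=1$.
\end{proof}

\subsection{Gluing}\label{gluing}

It remains to realize the $\phi_e$ by a homeomorphism of each Seifert fibered piece. For a minor piece the two fibers form a basis of the boundary homology, $\phi_e$ respects them up to sign, and all four choices of sign are realized by homeomorphisms.

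Let $X$ be a major piece. On each boundary torus choose a positive basis $(s_e,h_e)$ with $h_e$ a fiber, and let $(s'_e,h'_e)$ be its image under $\phi_e$. Fill $X$ along the slopes $ps_e+h_e$ and $X'$ along the slopes $ps'_e+h'_e$, where $p$ is a large prime. The resulting closed manifolds have geometry $\widetilde{\SL}_2$, and $\Phi_v$ descends to an isomorphism of their completed fundamental groups. By Theorem \ref{wilkes} they are homeomorphic. The new singular fibers are the only ones of order $p$ and all have the same invariant, so the homeomorphism preserves orientation.

Therefore $X$ and $X'$ have the same base, the same singular fibers, and the same Euler number relative to the sections $s_e$ and $s'_e$. By the classification of Seifert fibrations, there is a homeomorphism $X\to X'$ inducing $\pm\phi_e$ on each $T_e$. If the base is orientable, orient the $h_e$ coherently. The $h'_e$ are then coherently oriented too, because the fiber is central, and we can take all the signs to be positive. If the base is not orientable, each sign can be changed by sliding the boundary circle around an orientation-reversing loop.

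These homeomorphisms preserve orientation and agree up to isotopy on the tori. So $P=P'$, and Theorem \ref{rigidity} is proved.\qed

\section{The congruence property}\label{congruence}

We now prove Theorem C. The idea of letting the Galois group act on traces of periodic operators is taken from the work of Bantay \cite{Bantay} and Ng--Schauenburg \cite{NS}. They have a category in which to find such operators; we find them on closed surfaces.

\subsection{Projections attached to curves}

Let $Z$ be a unitary TQFT. Let $T=S^1\times S^1$, with the factors in homology classes $s$ and $h$. Let $R$ be the unitary representation of $\Gamma=\SL(2,\Z)$ on $V=Z(T)$.

Taking products with the circle $h$ gives a unitary $2$-dimensional TQFT. So $V$ is a commutative Frobenius algebra with an orthogonal basis of minimal idempotents $p_a$, and its counit takes the value $\epsilon_a=\|p_a\|^2$ on $p_a$ \cite{DJ}.

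Let $\gamma$ be an oriented simple closed curve in a closed surface $\Sigma$. Remove a neighborhood of $\gamma\times\frac12$ from $\Sigma\times[0,1]$. Identify the new boundary with $T$, so that $h$ is parallel to $\gamma$ in $\Sigma\times\frac12$ and $s$ is a meridian, and insert the vector $p_a$. This defines an operator $P_a(\gamma)$ on $Z(\Sigma)$. Inserting vectors along two parallel curves is the same as inserting their product along one, so $P_a(\gamma)$ is idempotent. The operators of disjoint curves commute, and the construction is natural under diffeomorphisms.

On $V$, the operator $P_a(h)$ is multiplication by $p_a$. By naturality, for every primitive $\gamma\in H_1(T)$ the $P_a(\gamma)$ are a complete system of rank one orthogonal projections. They span a maximal abelian algebra $\mathcal A_\gamma$. For primitive $\gamma=\alpha s+\beta h$ with $\alpha>0$, put
\[
\Pi_{ab}(x)=\tr\big(P_a(\gamma)P_b(h)\big)\in[0,1],\qquad x=\beta/\alpha.
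\]
The twist along $h$ commutes with $P_b(h)$, so this depends only on $x\in\Q/\Z$.

\subsection{Galois symmetry}

\begin{lemma}\label{galois}
The matrix $\Pi(x)$ takes only finitely many values. There is an integer $N_0$ such that $\Pi(kx)=\Pi(x)$ whenever $k\equiv1\pmod{N_0}$ and $k$ is prime to the order of $x$.
\end{lemma}

\begin{proof}
Take the product of a punctured torus with the circle, and insert $P_a(\gamma)$ along the vertical torus over a nonseparating curve. The copairing of $V$ is $\sum p_b\otimes p_b/\epsilon_b$, so the resulting vector is
\[
u_a(x)=\sum_b\Pi_{ab}(x)\,p_b/\epsilon_b .
\]
Fix labels $a,a',c$ and put
\[
t(x,x')=\big\langle P_c(s)\,u_a(x),\,u_{a'}(x')\big\rangle .
\]
This is the invariant of $Y=\Sigma_2\times S^1$, where $\Sigma_2$ has genus two, with three insertions. They lie in the vertical tori over a nonseparating curve $c_1$ in one handle, a nonseparating curve $c_2$ in the other, and the separating curve $c_0$. Their slopes are $x$, $x'$ and $0$ respectively.

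Let $D$ be a common denominator of $x$ and $x'$. Choose $\phi:\Sigma_2\to\R/\Z$ which is linear on each $c_i$ and has degrees $Dx$, $Dx'$ and $0$ on $c_1$, $c_2$ and $c_0$. Then $(y,\theta)\mapsto D\theta-\phi(y)$ fibers $Y$ over the circle. The fiber $\Sigma$, which may be disconnected, is the $\Z/D$-cover of $\Sigma_2$ classified by $\phi$. The monodromy $f$ is a standard generator of the deck group.

The surface $\Sigma$ meets each of the three tori in parallel copies of the inserted curve. It is transverse to the tori, so it gives these curves the same framing. Let $E$ be the product of the corresponding idempotents on $Z(\Sigma)$, over all the copies. Parallel copies have the same effect as one, so
\[
t(x,x')=\tr\big(Z(f)E\big).
\]
Here $E$ is an idempotent commuting with $Z(f)$, and $f^D=1$. So $t(x,x')$ is a sum of $D$-th roots of unity. The Galois automorphism $\sigma_k$ which raises these to the $k$-th power replaces $f$ by $f^k$. The cover $\Sigma$ with generator $f^k$ is classified by $k^{-1}\phi$. Hence
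\begin{equation}\label{sigma}
\sigma_k\,t(kx,kx')=t(x,x')\qquad\text{for }k\in(\Z/D)^\times.
\end{equation}

On the other hand, all the numbers $t(x,x')$, for all labels, lie in the field generated by the $\epsilon_b$ and the matrix entries of $R$ in the basis $p_b$. This field is finitely generated, so its algebraic elements form a number field. Thus the $t(x,x')$ all lie in one ring $\Z[e^{2\pi i/N_0}]$. They are bounded, because the $u_a(x)$ are. By \eqref{sigma} their conjugates are bounded too. So they take only finitely many values.

Let $v_c$ be a unit vector in the image of $P_c(s)$, so that
\[
t(x,x')=\langle u_a(x),v_c\rangle\,\overline{\langle u_{a'}(x'),v_c\rangle}.
\]
For each $c$, either $\langle u_a(x),v_c\rangle=0$ for all $a$ and $x$, or we can fix $a'$ and $x'$ making the second factor nonzero. Enlarge $N_0$ so that $N_0x'=0$ for these finitely many $x'$. Then $\langle u_a(x),v_c\rangle$ takes finitely many values. By \eqref{sigma}, it is unchanged when $x$ is replaced by $kx$ with $k$ as in the statement, since $\sigma_k$ fixes $t$ and $kx'=x'$. The $v_c$ form a basis of $V$, so the lemma follows.
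\end{proof}

\subsection{Proof of Theorem C}

Let $\vartheta\in\Gamma$ be the twist along $s$ with $\vartheta^jh=js+h$. Since $R(\vartheta)$ is unitary, some sequence of its positive powers tends to the identity. Along this sequence $\Pi(1/j)$ tends to the identity matrix. By Lemma \ref{galois} it equals the identity matrix for some $j$, which means that $R(\vartheta)^j$ commutes with $\mathcal A_h$. Let $N$ be a common multiple of $j$, $N_0$ and $12$.

Let $g\in\Gamma(N)$ and write $gh=\alpha s+\beta h$. Replacing $g$ by its inverse if necessary, assume $\alpha\geq0$. If $\alpha=0$ then $gh=h$. Otherwise $\Pi(\beta/\alpha)=\Pi(1/\alpha)$ by Lemma \ref{galois}, and this is the identity matrix because $j$ divides $\alpha$. In both cases $P_a(gh)=P_a(h)$ for all $a$. So $R(g)$ commutes with $\mathcal A_h$, and therefore lies in it.

Since $\Gamma(N)$ is normal, $R(g)$ lies in every $\mathcal A_\gamma$. The twist along $\gamma$ commutes with $\mathcal A_\gamma$, and twists generate $\Gamma$. Hence $R$ kills $[\Gamma,\Gamma(N)]$.

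It remains to see that this group contains $\Gamma(2N)$. Since $12$ divides $N$, we have $\Gamma(N)\subset[\Gamma,\Gamma]$. By the five-term exact sequence, $\Gamma(N)/[\Gamma,\Gamma(N)]$ is then a quotient of $H_2(\SL(2,\Z/N))$, which has order two \cite{Beyl}. The map
\[
I+N\begin{pmatrix}a&b\\c&d\end{pmatrix}\longmapsto a+b+c\pmod2
\]
is a nontrivial conjugation-invariant homomorphism on $\Gamma(N)$. So its kernel is $[\Gamma,\Gamma(N)]$, and this kernel contains $\Gamma(2N)$.\qed

\section{Limits of the main theorems}\label{limits}

\subsection{The original ordering}

No order-preserving reparametrization $\bar c$ of the complexity of \cite{CFW} satisfies Theorem B. Suppose one did, and put $x_k=\bar c(\#^kS^1\times S^2)$. That complexity compares first the number of components and then the untwisted Dijkgraaf--Witten invariants. So the $x_k$ increase strictly and are bounded above by $\bar c(S^3\sqcup S^3)$. The genus one splitting of $S^3$ gives $x_0^2<x_1^2$, so $x_1>0$. Splittings along $S^2$ give $x_{2k+2}^2<x_{2k}x_{2k+4}$. Hence $x_{2k}\to\infty$, a contradiction.

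\subsection{Other functionals}

By Theorem A, no positive combination of unitary TQFTs is positive definite on $\mathcal N(S)$. Theorem B gets past the Anosov bundles by using functions that are only known to be positive on pairs of manifolds. We do not know whether the two conclusions can be combined.

\begin{question}
Is there a linear functional $L$ on $\M$, necessarily not a combination of unitary TQFTs, with $L(\langle v,v\rangle)>0$ for all $S$ and all nonzero $v\in\M(S)$?
\end{question}

\appendix

\section{Gauging and the $\SU(n)$ theories}\label{app}

\subsection{Gauging}\label{gauging}

For a finite group $G$, a \emph{unitary $G$-theory} $W$ is defined like a unitary TQFT, but on bordisms equipped with principal $G$-bundles. Summing over bundles turns it into a unitary TQFT $Z$ with
\[
Z(M)=\frac1{|G|}\sum_{\psi:\pi_1(M)\to G}W(M,\psi)
\]
for closed connected $M$; see \cite{FQ,SW}. The state space is $Z(S)=\bigoplus_EW(S,E)^{\mathrm{Aut}(E)}$, summed over isomorphism classes of bundles. Weighting the inner product on each summand by $1/|\mathrm{Aut}(E)|$ makes $Z$ unitary.

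We use two kinds of $G$-theory. The twisted Dijkgraaf--Witten theories have $W(M,\psi)=\omega(\psi_*[M])$, where $\omega$ is any character of $H_3(G;\Z)$ \cite{FQ}. The others evaluate a given theory on the covering space associated to a finite $G$-set.

\subsection{The $\SU(n)$ theories}\label{sun}

The modular category of $\SU(n)$ at level $r-n$ is unitary \cite{Wenzl}, and its anomaly is a root of unity. So some tensor power of its Reshetikhin--Turaev theory $\tau$ is a unitary TQFT in our sense \cite{Turaev}. We only ever use $\tau$ up to roots of unity, or through its absolute value.

Let $X$ and $Y$ be the weight and root lattices, and $\rho$ the half-sum of the positive roots. The labels are the weights $\mu$ in the open alcove of size $r$, and the trivial label is $\rho$. The state space of the torus has an orthonormal basis $e_\mu$, given by solid tori with labeled cores. It carries a projective unitary representation $R$ of $\SL(2,\Z)$, written in the basis (meridian, longitude). This representation is projectively trivial on some $\Gamma(N)$ \cite{KP}, and we take $N$ divisible by $4r$. Let $\delta_\mu>0$ be the entries in row $\rho$ of the unitary $S$-matrix.

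For an oriented surface $F$ with boundary, take the fiber of $F\times S^1$ as the meridian on each boundary torus. The Verlinde formula \cite{Turaev} says that
\begin{equation}\label{product}
\tau(F\times S^1)\doteq\sum_\mu\delta_\mu^{\chi(F)}\,e_\mu\otimes\dots\otimes e_\mu .
\end{equation}
In particular, a circle bundle $Q$ over a closed oriented surface of Euler characteristic $\chi$, with Euler number divisible by $N$, has
\begin{equation}\label{bundle}
|\tau(Q)|=\sum_\mu\delta_\mu^\chi .
\end{equation}

If $U\in\SL(2,\Z)$ has first column $(a,c)$ with $c>0$, then by \cite[\S2]{HT}, which extends \cite{Jeffrey},
\[
R(U)_{\mu\rho}=K\sum_{\nu\in Y/cY}\sum_{w}\det(w)\exp\frac{\pi i}{rc}\Big(a|\mu+r\nu|^2-2\langle\mu+r\nu,w\rho\rangle\Big).
\]
Here $w$ runs over the Weyl group, and $K\doteq n^{-1/2}(rc)^{-(n-1)/2}$ does not depend on $\mu$. When $c$ divides $r$, the sum over $\nu$ is a character sum, because $Y$ is even. We obtain
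\begin{equation}\label{divides}
R(U)_{\mu\rho}=Kc^{n-1}\,e^{\pi ia|\mu|^2/rc}\sum_{w:\ w\rho\equiv a\mu\ \mathrm{mod}\ cX}\det(w)\,e^{-2\pi i\langle\mu,w\rho\rangle/rc}.
\end{equation}
Conventions of orientation may replace these numbers by their complex conjugates throughout, which affects none of our arguments.

For $n=2$ we write $j$ for the label $j\rho$, where $0<j<r$. Then $|\rho|^2=\frac12$ and $\delta_j=\sqrt{2/r}\,\sin(\pi j/r)$. The representation $R$ is the odd part of the Weil representation on $\C[\Z/2r]$, with $e_{-j}=-e_j$. In particular, a matrix which is upper triangular modulo $4r$, with upper left entry $a$, sends $e_j$ to a unimodular multiple of $e_{aj}$.

\subsection{Line bundles}\label{lines}

Suppose $2n$ divides $r-n$. The object $J$ with highest weight $(r-n)\omega_1$ is invertible, and $J^{\otimes a}$ has highest weight $(r-n)\omega_a$ for $0<a<n$. It has dimension $1$. Its conformal weight $(r-n)(n-1)/2n$ is an integer, so its twist is trivial. Hence the operator of a bordism containing an oriented tangle labeled by $J$ is unchanged by changes of framing, by oriented band moves, and by births and deaths of unknots.

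Given a bordism with a complex line bundle, label the zero set of a generic section by $J$. Two sections which agree on the boundary are joined by a generic homotopy, along which the zero set changes only by isotopy and the moves above. So $\tau$ extends to bordisms with line bundles, and the same tensor power of it is a unitary theory.

A character $\xi$ of $\pi_1(M)$ is \emph{admissible} if it is trivial, or if it has finite order and $2n$ divides $r-n$. We write $\tau(M,\xi)$ for the invariant of the associated line bundle. A monomial representation of $G$ assigns to each $G$-bundle a finite cover with a line bundle, and so gives a unitary $G$-theory whose values are a fixed power of these invariants. Finally, $\tau(S^3)\ne0$, and the usual formulas hold:
\begin{equation}\label{sum}
\tau(M_1\#M_2,\xi)\,\tau(S^3)\doteq\tau(M_1,\xi)\,\tau(M_2,\xi),\qquad\tau(S^1\times S^2,\xi)\doteq1 .
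\end{equation}
The second holds because a flat line bundle on $S^1\times S^2$ is topologically trivial.

\begin{thebibliography}{99}

\bibitem{Agol} I. Agol, \emph{The virtual Haken conjecture}, Doc. Math. 18 (2013).

\bibitem{Bantay} P. Bantay, \emph{The kernel of the modular representation and the Galois action in RCFT}, Comm. Math. Phys. 233 (2003).

\bibitem{Beyl} F. R. Beyl, \emph{The Schur multiplicator of $\SL(2,\Z/m\Z)$ and the congruence subgroup property}, Math. Z. 191 (1986).

\bibitem{BCR} M. Bridson, M. Conder and A. Reid, \emph{Determining Fuchsian groups by their finite quotients}, Israel J. Math. 214 (2016).

\bibitem{CFW} D. Calegari, M. Freedman and K. Walker, \emph{Positivity of the universal pairing in 3 dimensions}, J. Amer. Math. Soc. 23 (2010); arXiv:0802.3208.

\bibitem{Cohen} M. Cohen, \emph{A course in simple-homotopy theory}, Springer, 1973.

\bibitem{DJ} B. Durhuus and T. J\'onsson, \emph{Classification and construction of unitary topological field theories in two dimensions}, J. Math. Phys. 35 (1994).

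\bibitem{FQ} D. Freed and F. Quinn, \emph{Chern--Simons theory with finite gauge group}, Comm. Math. Phys. 156 (1993).

\bibitem{FKNSWW} M. Freedman, A. Kitaev, C. Nayak, J. Slingerland, K. Walker and Z. Wang, \emph{Universal manifold pairings and positivity}, Geom. Topol. 9 (2005).

\bibitem{Funar} L. Funar, \emph{Torus bundles not distinguished by TQFT invariants}, Geom. Topol. 17 (2013); arXiv:1101.0509.

\bibitem{HT} S. K. Hansen and T. Takata, \emph{Reshetikhin--Turaev invariants of Seifert 3-manifolds for classical simple Lie algebras, and their asymptotic expansions}, arXiv:math/0209403.

\bibitem{Hempel} J. Hempel, \emph{Some 3-manifold groups with the same finite quotients}, arXiv:1409.3509.

\bibitem{Hou} Y. Hou, \emph{Cubical residual complexes and profinite rigidity of real hyperbolic lattices}, arXiv:2609.16020.

\bibitem{Jeffrey} L. Jeffrey, \emph{Chern--Simons--Witten invariants of lens spaces and torus bundles, and the semiclassical approximation}, Comm. Math. Phys. 147 (1992).

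\bibitem{KP} V. Kac and D. Peterson, \emph{Infinite-dimensional Lie algebras, theta functions and modular forms}, Adv. Math. 53 (1984).

\bibitem{Liu} Y. Liu, \emph{On Hempel pairs and Turaev--Viro invariants}, arXiv:2303.14775.

\bibitem{Lovasz} L. Lov\'asz, \emph{Operations with structures}, Acta Math. Acad. Sci. Hungar. 18 (1967).

\bibitem{LW} J. Luecke and Y.-Q. Wu, \emph{Relative Euler number and finite covers of graph manifolds}, in Geometric topology (Athens, GA, 1993), Amer. Math. Soc., 1997.

\bibitem{NS} S.-H. Ng and P. Schauenburg, \emph{Congruence subgroups and generalized Frobenius--Schur indicators}, Comm. Math. Phys. 300 (2010).

\bibitem{PW} P. Przytycki and D. Wise, \emph{Mixed 3-manifolds are virtually special}, J. Amer. Math. Soc. 31 (2018).

\bibitem{Sawin} S. Sawin, \emph{Direct sum decompositions and indecomposable TQFTs}, J. Math. Phys. 36 (1995).

\bibitem{Schinzel} A. Schinzel, \emph{Primitive divisors of the expression $A^n-B^n$ in algebraic number fields}, J. Reine Angew. Math. 268/269 (1974).

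\bibitem{SW} C. Schweigert and L. Woike, \emph{Orbifold construction for topological field theories}, J. Pure Appl. Algebra 223 (2019).

\bibitem{Turaev} V. Turaev, \emph{Quantum invariants of knots and 3-manifolds}, de Gruyter, 1994.

\bibitem{Wenzl} H. Wenzl, \emph{$C^*$ tensor categories from quantum groups}, J. Amer. Math. Soc. 11 (1998).

\bibitem{Wilkes17} G. Wilkes, \emph{Profinite rigidity for Seifert fibre spaces}, Geom. Dedicata 188 (2017); arXiv:1512.05587.

\bibitem{Wilkes18} G. Wilkes, \emph{Profinite rigidity of graph manifolds and JSJ decompositions of 3-manifolds}, J. Algebra 502 (2018).

\bibitem{WZ17} H. Wilton and P. Zalesskii, \emph{Distinguishing geometries using finite quotients}, Geom. Topol. 21 (2017).

\bibitem{WZ19} H. Wilton and P. Zalesskii, \emph{Profinite detection of 3-manifold decompositions}, Compos. Math. 155 (2019); arXiv:1703.03701.

\bibitem{Xu25} X. Xu, \emph{Profinite almost rigidity in 3-manifolds}, arXiv:2410.16002.

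\bibitem{Xu26} X. Xu, \emph{Profinite rigidity in lattices of $\mathrm{PSL}(2,\C)$}, arXiv:2608.07350.

\end{thebibliography}

\end{document}
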